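# Whitney stratified spheres with no Whitney triangulation

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $n\ge3$ we construct a topological $n$-sphere in $\mathbb R^{n+1}$ that is Whitney and Verdier stratified by two real-analytic strata, but has no Whitney triangulation or cellulation. For $n\ge5$ it has not even an $(a)$-regular one. The construction also disproves Goresky's conjecture on Whitney homology and the smooth Whitney fibering conjecture. Finally, a real algebraic hypersurface in $\mathbb R^5$ shows that Whitney regularity is not preserved by generic hyperplane sections containing a stratum. This settles the case left open by Navarro Aznar and Trotman in 1981.

## 1. Introduction

Trotman and Valette [TV] study which properties of subanalytic Whitney stratifications survive when tameness is weakened. Their central object is a *wing*: a manifold of dimension $\dim X+1$ attached to a stratum $X$. Pawłucki [Pa] proved that a Whitney regular subanalytic wing, together with $X$, is locally a finite union of $C^1$ manifolds with boundary. In [TV] this is extended to polynomially bounded o-minimal structures, and to all o-minimal structures under a quantitative condition implied by Verdier's condition $(w)$. Such conditions control normal cones with no tameness at all [OT].

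We show that without tameness, regular wings need not exist, even under $(w)$. This answers the first three of the following four problems. The fourth is answered by a separate algebraic example.

### Previous results

**Triangulation.** Every Whitney stratified set can be triangulated [G1]. The Whitney triangulation problem asks whether the open simplices can be chosen to form a Whitney stratification, in the given embedding. The cellulation conjecture asks the same for cells. See [G2], [Mu2], [Tr]. The answer is yes for semialgebraic sets (Shiota [Sh]) and for sets definable in any o-minimal structure (Czapla [Cz]).

**Homology.** Goresky [G2] defined the set $WH_d(S)$ of cobordism classes of Whitney stratified cycles in a compact Whitney stratified set $S$. He proved that the natural map $WH_d(S)\to H_d(S)$ is bijective for manifolds, and that its cohomological analogue is always bijective. He conjectured bijectivity in general; see also [Mu1].

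**Fibering.** Parusiński and Păunescu [PP] proved that an analytic set has *some* stratification with local trivializations whose leaves have continuously varying tangent spaces. The smooth Whitney fibering conjecture [MT] asserts this property for *every* Whitney stratification. It holds along one-dimensional strata, by continuous lifting of vector fields [dP]. A proof in general was published in [MPT].

**Generic sections.** Condition $(b^*)$ asks that Whitney's condition $(b)$ survive intersection with generic submanifolds containing the small stratum $X$; see [TV, §2]. For complex analytic strata, $(b)$ implies $(b^*)$ [Te]. For subanalytic strata, Navarro Aznar and Trotman [NT] proved this when $\dim X=1$, and proved the analogues for Kuo's $(r)$ and Verdier's $(w)$ in all dimensions. The case $\dim X\ge2$ was left open.

### New results

Let $S=X\cup Y$ be a closed set with two strata, where $X\subset\overline Y$. A **wing at $x_0\in X$** is a $C^1$ submanifold $W\subset Y$ of dimension $\dim X+1$ such that $x_0\in\overline W$ and $W\cap U$ is closed in $Y\cap U$ for some open $U\ni x_0$. It is $(a)$- or $(b)$-regular if the pair $(W,X)$ satisfies that condition at $x_0$.

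A **cellulation** of a compact set is a finite CW decomposition whose open cells are $C^1$ submanifolds of the ambient space. It is $(a)$- or $(b)$-regular if every pair of cells is. This includes triangulations. We do not require compatibility with a given stratification.

**Theorem 1.** *For every $n\ge3$ there is a set $S=S_n\subset\mathbb R^{n+1}$, homeomorphic to the $n$-sphere, with a Whitney stratification into two connected real-analytic strata $X$ and $Y$. The stratum $X$ is a circle if $n=3$ and a $2$-torus if $n\ge4$. The stratification satisfies $(w)$, is normally pseudo-flat, and has the following properties.*

1. *There is no $(b)$-regular wing at any point of $X$. If $n\ge5$, there is no $(a)$-regular wing.*
2. *$S$ has no $(b)$-regular cellulation, hence no Whitney triangulation. If $n\ge5$, it has no $(a)$-regular cellulation.*
3. *If $n\ge4$, no $x_0\in X$ has an open neighbourhood $U$ such that $Y\cap U$ is partitioned into $C^1$ surfaces, each closed in $U$, whose tangent plane at $p$ tends to $T_{x_0}X$ as $p\to x_0$. In particular, no local trivialization along $X$ has leaves with continuously varying tangent planes.*

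Part 3 contradicts the general fibering statement of [MPT]. I do not analyse the proof given there. The counterexample is independent of that paper and is proved in full below.

**Theorem 2.** *Goresky's map is in general neither surjective nor injective.*

1. *There is a compact Whitney stratified set $S'\subset\mathbb R^4$ with $H_2(S')\cong\mathbb Z$ for which $WH_2(S')\to H_2(S')$ is zero.*
2. *For $n\ge4$ the set $WH_2(S_n)$ is infinite, although $H_2(S_n)=0$.*

**Theorem 3.** *In $\mathbb R^5$ with coordinates $(s,t,x,y,z)$, put $R=x^2+y^2+z^2$, $q=sy-tx$, and*
$$V=\{z^3(R^2+q^2)^3=R^5q^3\},\qquad X=\{R=0\},\qquad Y=V\setminus X .$$
*Then $\{X,Y\}$ is a Whitney stratification of $V$. For every hyperplane $H=\{z=\alpha x+\beta y\}$ with $(\alpha,\beta)\ne(0,0)$, the smooth part of $Y\cap H$ fails condition $(a)$ over $X$ at $0$. Hence $(b)$ does not imply $(b^*)$, even for real algebraic hypersurfaces.*

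### The idea

Whitney's conditions say that certain directions are almost tangent to $Y$ at each point. They do not make those directions integrable. We cut very fine screw threads into $Y$, with grooves that almost follow the required directions. A short path cannot cross many threads, so it must follow the grooves. The grooves do not close up around small loops, whereas a wing would provide short closed lifts of those loops.

The threads are corrugations in the spirit of Nash [Na]. The obstruction resembles the absence of Lipschitz surfaces in the Heisenberg group [AK]. Neither result is used.

### Conventions

Let $W$ and $A$ be disjoint $C^1$ submanifolds and let $x_0\in A$. Consider sequences $p_i\in W$ and $q_i\in A$ tending to $x_0$, with $T_{p_i}W\to\tau$. Condition $(a)$ at $x_0$ requires $T_{x_0}A\subset\tau$. Condition $(b)$ requires $\tau$ to contain every limit of the lines $p_iq_i$.

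Both conditions are $C^1$ invariant. Condition $(b)$ implies $(a)$, and it implies $\dim A<\dim W$ if $x_0\in\overline W$; see [Ma, §2] and [Tr].

Condition $(w)$ requires that, locally, unit vectors of $T_qA$ lie within $O(|p-q|)$ of $T_pW$. It is $C^2$ invariant. Normal pseudo-flatness means that the projection of the normal cone to the stratum is open [TV, §2].

Whitney stratifications are locally finite and satisfy the frontier condition. Homology has integer coefficients.

## 2. Threads

Fix $n\ge3$. Put $k=1$ if $n=3$, put $k=2$ if $n\ge4$, and let $m=n-k$. Let $T=\mathbb R^k/\mathbb Z^k$. We work in the flat manifold
$$E=T\times\mathbb R^m\times\mathbb R$$
with coordinates $(x,y,z)$. Write $r=|y|$, $u=y/r$ and $\pi(x,y,z)=x$. Identify $T$ with $X=T\times0\times0$. Near $X$, the stratum $Y$ will be the graph of a function on
$$M=\{(x,y):0<r<1\}.$$

For a path $c$ and a function $\ell$ with values in $\mathbb R$ or $\mathbb R/2\pi\mathbb Z$, let $\Delta_c\ell$ be the increment of a continuous real lift of $\ell\circ c$.

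**Lemma 4.** *Let $O\subset M$ be open, let $C\subset O$ be compact, let $\ell_1,\dots,\ell_d:O\to\mathbb R/2\pi\mathbb Z$ be smooth, and let $\varepsilon>0$. There are $h\in C_c^\infty(O)$ and $\beta>0$ with the following properties.*

*(i) $|h|\le\varepsilon$, and $|dh(v)|\le\varepsilon|v|$ for every $v\in\bigcap_\nu\ker d\ell_\nu$.*

*(ii) Suppose $f$ is continuous and $|f-h|\le\beta$ on $C$. If $c$ is a path in $C$ and $(c,f\circ c)$ has length at most $1$, then $|\Delta_c\ell_\nu|\le1$ for all $\nu$.*

*Proof.* We use induction on $d$. For $d=0$ take $h=0$ and $\beta=1$.

Let $h'$ and $\beta'$ work for $\ell_1,\dots,\ell_{d-1}$ and $\varepsilon/2$. Choose $\chi\in C_c^\infty(O)$ with $0\le\chi\le1$ and $\chi=1$ on $C$. Choose $a>0$, and then a positive integer $N$, such that
$$a\le\beta'/2,\qquad a\max(1,\sup|d\chi|)\le\varepsilon/2,\qquad (N/\pi-2)a>1+\sup|dh'| .$$
Put
$$h=h'+a\chi\cos(N\ell_d),\qquad\beta=a/2 .$$
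Property (i) holds because the cosine has zero derivative along $\ker d\ell_d$.

Let $f$ and $c$ be as in (ii). On $C$ we have $|f-h'|\le3a/2\le\beta'$, so the conclusion holds for $\nu<d$.

Suppose $|\Delta_c\ell_d|>1$. Then a lift of $N\ell_d\circ c$ passes in order through at least $N/\pi-1$ consecutive multiples of $\pi$. At these times $(f-h')\circ c$ is alternately $\ge a/2$ and $\le-a/2$. Its total variation is therefore at least $(N/\pi-2)a$. The length hypothesis bounds this variation by $1+\sup|dh'|$, a contradiction. ∎

## 3. Construction of the spheres

Call the orthonormal vectors $\partial_{x_1},\dots,\partial_{x_k},\partial_r$ on $M$ *basic*. We define a family of *blocks* $(O,C,(\ell_\nu))$ to which Lemma 4 will be applied. The sets $O$ will be pairwise disjoint, locally finite in $M$, and contained in $\{r<1/2\}$. At each point of a block, every basic vector $v$ will have a correction $\tilde v$ with
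$$d\ell_\nu(\tilde v)=0\ \text{ for all }\nu,\qquad |\tilde v-v|\le r. \tag{1}$$
Throughout, $j\ge10$ and $r_j=2^{-j}$.

### Blocks for $n=3$

Write $y=re^{i\phi}$. Choose a sequence $(x_j)$ in $T$ all of whose tails are dense. In the $(x,r)$ half-cylinder, let $D_j$ be the closed disc with centre $(x_j,r_j)$ and radius $\delta_j=r_j/10$. Let $(\rho,\theta)$ be polar coordinates about its centre.

Choose an integer $\mu_j\ge2/\delta_j$ and put
$$O_j=\{\delta_j/2<\rho<2\delta_j\},\qquad C_j=\{\rho=\delta_j\},\qquad \ell=\mu_j\phi-\theta ,$$
with $\phi$ unrestricted. The sets $O_j$ have disjoint ranges of $r$. The vector
$$\tilde v=v+\mu_j^{-1}d\theta(v)\,\partial_\phi$$
satisfies (1), since $|d\theta(v)|\le2/\delta_j$ and $|\partial_\phi|=r$.

### Blocks for $n\ge4$

Let $\phi^+$ and $\phi^-$ be the stereographic charts of the unit sphere $\mathbb S^{m-1}$ from two opposite poles, with values in $\mathbb R^{m-1}$. We regard them as functions of $u=y/r$. Every $u$ satisfies $|\phi^\sigma(u)|\le1$ for some sign $\sigma$. The spherical metric is $4|d\phi|^2/(1+|\phi|^2)^2$, so the coordinate vectors $\partial/\partial\phi^\sigma_\nu$ have length at most $2r$ in $M$.

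Choose pairwise disjoint finite sets $Z_j^\sigma\subset T$ such that every point of $T$ is within $r_j^2$ of $Z_j^\sigma$. Choose $0<\delta_j\le r_j^4$ so small that distinct points of
$$\bigcup_{|j'-j|\le4}\bigl(Z_{j'}^+\cup Z_{j'}^-\bigr)$$
are more than $10\delta_j$ apart.

For $\zeta\in Z_j^\sigma$, let $(\rho,\theta)$ be polar coordinates about $\zeta$ in $T$. For each integer $i$ with $1\le i\le\min(2,m-1)$, define a block by
$$O=\{|\rho-i\delta_j|<\delta_j/2,\ \ r_j/4<r<4r_j,\ \ |\phi^\sigma|<3\},$$
$$C=\{\rho=i\delta_j,\ \ r_j/3\le r\le3r_j,\ \ |\phi^\sigma|\le2\},$$
with the $m-1$ functions, taken modulo $2\pi$,
$$\ell_i=4\phi_i^\sigma/\delta_j-\theta,\qquad \ell_\nu=4\phi_\nu^\sigma/\delta_j\quad(\nu\ne i).$$
If two different blocks have overlapping ranges of $r$, their projections to $T$ are disjoint. The vector
$$\tilde v=v+\tfrac14\delta_j\,d\theta(v)\,\partial/\partial\phi_i^\sigma$$
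satisfies (1).

### The set $S$

Apply Lemma 4 to each block with $\varepsilon=\frac14\inf_Or^2$. Let $f_0\in C^\infty(M)$ be the sum of the resulting functions $h$. Outside the blocks put $\tilde v=v$. Since $|\tilde v|\le2$, we have $|f_0|\le r^2/4$ and $|df_0(\tilde v)|\le r/2$.

Embed $T$ in the unit sphere $\mathbb S^n$ as a great circle if $k=1$, and as the Clifford torus in $\mathbb S^3\subset\mathbb S^n$ if $k=2$. The normal bundle is trivial, so there is a tubular neighbourhood $\iota:T\times\{|y|<2\}\to\mathbb S^n$. Extend $f_0$ by zero to $\mathbb S^n\setminus T$, which is analytically isomorphic to an open subset of $\mathbb R^n$.

Whitney's approximation theorem [Wh, Lemma 6] says that on such a set a smooth function and its differential can be approximated by an analytic function and its differential, within any positive continuous error. So there is an analytic $f:\mathbb S^n\setminus T\to(-\frac12,\frac12)$ such that

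- $|f-f_0|\le r^2/4$ and $|df-df_0|\le r/4$ on $M$;
- $|f-f_0|\le\beta$ on the set $C$ of each block, where $\beta$ is that block's constant.

Thus Lemma 4(ii) applies to $f$ in every block, and on $M$ we have
$$|f|\le r^2,\qquad|\tilde v-v|\le r,\qquad|df(\tilde v)|\le r. \tag{2}$$

Extend $f$ continuously by $0$ on $T$, and define
$$S=\{(1+f(p))\,p:\ p\in\mathbb S^n\},\qquad X=T,\qquad Y=S\setminus X .$$
Then $S$ is homeomorphic to $\mathbb S^n$, and $X$ and $Y$ are connected analytic submanifolds. In the coordinates $(x,y,z)\mapsto(1+z)\iota(x,y)$, the stratum $Y$ is the graph $z=f(x,y)$ near $X$. From now on we use these coordinates and the flat metric of $E$.

**Lemma 5.** *The pair $(Y,X)$ satisfies $(b)$ and $(w)$, and $S$ is normally pseudo-flat along $X$.*

*Proof.* Let $p=(x,y,f(x,y))$. By (2), for each basic $v$ the tangent vector $(\tilde v,df(\tilde v))\in T_pY$ is within $2r$ of $(v,0)$. There are at most three basic vectors. Hence every unit vector of
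$$P=TX\oplus\mathbb R\,(0,u,0)$$
is within $4r$ of $T_pY$. For $q\in X$ we have $r\le|p-q|$, and $(w)$ follows.

The secant $p-q$ is within $|f|\le r|p-q|$ of $P$, and $(b)$ follows.

Finally, $|f|\le r^2$ shows that $S$ has the same normal cone along $X$ as the round sphere. That cone is a bundle over $X$. ∎

### Holonomy for $n\ge4$

Let $p\in Y$ be close to $X$. Choose $j$, $\sigma$ and $\zeta\in Z_j^\sigma$ with
$$r_j\le r(p)<2r_j,\qquad|\phi^\sigma(p)|\le1,\qquad|\zeta-\pi(p)|\le r_j^2 .$$
Write $\phi=\phi^\sigma$. Let $\gamma_i\subset X$ be the circle of radius $i\delta_j$ about $\zeta$, and let $B_p\subset E$ be the closed ball of radius $r_j/10$ about $p$.

On $B_p$ we have $0.9\,r_j\le r\le2.1\,r_j$ and $|\phi|\le2$. By the formula for the spherical metric,
$$\phi\text{ is }(3/r_j)\text{-Lipschitz on }B_p. \tag{3}$$

Let $c$ be a path in $Y\cap B_p$ of length at most $1$ whose projection to $X$ lies on $\gamma_i$. Then $c$ lies over the set $C$ of the block indexed by $\zeta$ and $i$. Lemma 4(ii) gives
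$$\bigl\|\Delta_c\phi-\tfrac14\delta_j(\Delta_c\theta)\,e_i\bigr\|_\infty\le\tfrac14\delta_j , \tag{4}$$
where $e_i$ is the $i$-th basis vector of $\mathbb R^{m-1}$.

## 4. Failure of fibering

**Proposition 6.** *Let $n\ge4$, let $V\subset X$ be a neighbourhood of $x_0$, and let $L\ge1$. There is no sequence of $L$-Lipschitz maps $s_\nu:V\to Y$ with $\pi\circ s_\nu=\mathrm{id}$ and $s_\nu(x_0)\to x_0$.*

*Proof.* Take $p=s_\nu(x_0)$ with $\nu$ large, and use the notation above. The circle $\gamma_1$ lies within $2r_j^2$ of $x_0$. So $c=s_\nu(\gamma_1)$ is a closed loop in $Y\cap B_p$ of length at most $2\pi L\delta_j\le1$. It has $\Delta_c\phi=0$ and $\Delta_c\theta=2\pi$. This contradicts (4). ∎

**Proof of Theorem 1(3).** Suppose such a partition exists. Choose $\varepsilon>0$ such that $B(x_0,4\varepsilon)\subset U$ and, inside this ball, $\pi$ restricts on every leaf to a local diffeomorphism whose inverse derivative has norm at most $2$.

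Let $p\in Y\cap B(x_0,\varepsilon/2)$. Every segment in $X$ of length less than $\varepsilon$ starting at $\pi(p)$ lifts to the leaf through $p$. Indeed, partial lifts are $2$-Lipschitz and stay in $\overline B(x_0,3\varepsilon)$, which meets the leaf in a compact set.

These lifts depend continuously on the segment. They therefore form a $C^1$, $2$-Lipschitz section $s_p$ of $\pi$ over the $\varepsilon$-disc about $\pi(p)$, with values in $Y$. Restrict $s_p$ to the $\varepsilon/2$-disc about $x_0$ and let $p\to x_0$. This contradicts Proposition 6. ∎

## 5. Nonexistence of wings

We first show that a Whitney regular wing contains a Lipschitz graph.

**Lemma 7.** *Use coordinates $(x,y,z)\in\mathbb R^k\times\mathbb R^a\times\mathbb R^b$, where $b=0$ is allowed, and let $A=\mathbb R^k\times0\times0$. Let $U$ be an open neighbourhood of $0$. Let $W$ be a $(k+1)$-dimensional $C^1$ submanifold, closed in $U\setminus A$, with $0\in\overline W$ and $|z|\le|y|^2$ on $W$. Suppose $(W,A)$ satisfies $(b)$ at $0$.*

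*Then there are a ball $V\ni0$ in $\mathbb R^k$, a number $\varepsilon>0$, and a $C^1$ map $s:V\times(0,\varepsilon)\to W$ with $\|ds\|\le2$ that is a section of $g=(x,|y|)$.*

*Proof.* Note that $y\ne0$ on $W$. Let $p_i\to0$ in $W$, with $T_{p_i}W\to\tau$ and $y_i/|y_i|\to u$. Conditions $(a)$ and $(b)$ show that $\tau$ contains $A$ and $(0,u,0)$. By dimension, $\tau$ is their span.

The limit of $dg$ along the sequence is $(dx,\langle u,dy\rangle)$, which is an isometry on $\tau$. Hence, near $0$, the map $g|_W$ is a local diffeomorphism whose inverse derivative has norm at most $2$.

For small $V$ and $\varepsilon$, the map $g|_W$ is proper over $V\times(0,\varepsilon)$, because $W$ is closed in $U\setminus A$ and $|z|\le|y|^2$. So it is a covering there, and the covering is nonempty because $0\in\overline W$. The base is simply connected, so a section exists. ∎

### No $(b)$-regular wings

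Suppose there is a $(b)$-regular wing at $x_0$, and let $s$ be given by Lemma 7.

If $n\ge4$, the maps $s(\cdot,r)$ with $r\to0$ contradict Proposition 6.

If $n=3$, choose $j$ with $D_j\subset V\times(0,\varepsilon)$. The loop $c=s(\partial D_j)$ lies over $C_j$ and has length at most $4\pi\delta_j<1$. The circle-valued function $\phi\circ s$ is continuous on the whole disc $D_j$, so $\Delta_c\phi=0$. Hence $|\Delta_c\ell|=|\Delta_c\theta|=2\pi$, contrary to Lemma 4(ii).

### No $(a)$-regular wings for $n\ge5$

An $(a)$-regular wing may spiral, so Lemma 7 does not apply. We show instead that one of its one-dimensional fibres would contain a tripod.

Let $W$ be an $(a)$-regular wing at $x_0$. Replacing $W$ by $W\cap U$, we take it to be a closed submanifold of $Y\cap U$. We may also assume that $W$ is smooth. Indeed, $W$ has a compatible smooth structure, and its inclusion in $Y\cap U$ can be approximated in the strong $C^1$ topology by smooth closed embeddings [H, Chapter 2]. If the error tends to zero fast enough at $X$, the image is again an $(a)$-regular wing at $x_0$.

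By $(a)$, the map $\pi|_W$ is a submersion near $x_0$, and lifting vectors orthogonally to its fibres multiplies their lengths by at most $2$. We lift paths using this smooth connection.

Take $p\in W$ very close to $x_0$, with $j$, $\zeta$, $\phi$ and $B_p$ as in Section 3. The set $W\cap B_p$ is compact and $8r_j^2<r_j/10$. So every piecewise smooth path from $\pi(p)$ of length at most $4r_j^2$ has a lift from $p$, and the lift stays in the interior of $B_p$.

Lift the segment from $\pi(p)$ to $\zeta$, and call the endpoint $q$. It lies in the $1$-manifold
$$\Gamma=W\cap\pi^{-1}(\zeta)\cap\operatorname{int}B_p .$$

Put $\Theta=r_j^{-2}$. For $(i,\eta)\in\{(1,1),(1,-1),(2,1)\}$ and $t\in[0,1]$, consider the following loop at $\zeta$:

- go out to $\gamma_i$ along the ray $\theta=0$;
- turn along $\gamma_i$ through the angle $\eta t\Theta$;
- return radially to $\zeta$.

Its length is at most $4\delta_j+2\delta_j\Theta\le3r_j^2$, so it has a lift from $q$. Let $c_{i,\eta}(t)\in\Gamma$ be the endpoint of the lift. Then $c_{i,\eta}$ is a continuous path in $\Gamma$ starting at $q$.

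By (3), each of the two radial pieces changes $\phi$ by at most $12\delta_j/r_j$. Estimate (4) applies to the circular piece. Hence
$$\phi(c_{i,\eta}(t))-\phi(q)=\tfrac14\delta_j\Theta\,\eta t\,e_i+O(\delta_j/r_j).$$
With $\Phi=4(\phi-\phi(q))/(\delta_j\Theta)$, this reads
$$\Phi(c_{i,\eta}(t))=\eta t\,e_i+O(r_j),$$
where the constant depends only on $m$.

So the images of the three paths under $\Phi$ closely follow the segments from $0$ to $e_1$, $-e_1$ and $e_2$. For large $j$, none of the three paths contains the final point of another.

This is impossible in a $1$-manifold. Lift the three paths, from a common starting point, to the universal cover $\mathbb R$ of their component of $\Gamma$. Two of the final points lie on the same closed side of the starting point, and the nearer one lies on the path to the other.

This proves Theorem 1(1). ∎

## 6. Nonexistence of cellulations

**Proof of Theorem 1(2).** Let "regular" mean $(b)$-regular if $n\le4$ and $(a)$-regular if $n\ge5$. Suppose $S$ has a regular cellulation, with skeleta $K^d$.

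Let $G$ be the set of points of $X$ that have a neighbourhood in $X$ contained in a single open cell. Every nonempty open subset of $X$ is a finite union of its intersections with the cells. These intersections are locally closed, so one of them has interior. Thus $G$ is dense in $X$.

Let $x_0\in G$ lie in the cell $e$. Near $x_0$, the manifold $X$ is a $C^1$ submanifold of $e$. If $\dim e>k$, choose a $(k+1)$-dimensional $C^1$ submanifold $P\subset e$ containing a neighbourhood of $x_0$ in $X$. Limits of secants of a $C^1$ manifold are tangent to it, so $P\setminus X$ is a $(b)$-regular wing. This contradicts part 1.

Hence $\dim e=k$. By density, $X\subset K^k$. Since $e$ is open in $K^k$, the sets $K^k$ and $X$ coincide near $x_0$.

Now $W=K^{k+1}\setminus K^k$ is a $(k+1)$-dimensional $C^1$ submanifold of $Y$, and it is closed in $Y$ near $x_0$. If $x_0\in\overline W$, then $W$ is a regular wing, which again contradicts part 1. Therefore $K^{k+1}$ also coincides with $X$ near $x_0$.

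By excision, the composite
$$H_k(X)\longrightarrow H_k(K^{k+1})\longrightarrow H_k(K^{k+1},K^{k+1}\setminus\{x_0\})\cong\mathbb Z$$
sends the fundamental class $[X]$ to a generator. But $H_k(K^{k+1})\cong H_k(S)=0$, a contradiction. ∎

## 7. Whitney homology

We recall the definitions of [G2]. A Whitney $d$-chain in a stratified set $S$ is supported on a compact Whitney stratified subset $Z$ of dimension at most $d$, each stratum of which lies in a stratum of $S$. Its $d$-dimensional strata carry orientations and multiplicities. A cycle determines a class in $H_d(Z)$, and hence in $H_d(S)$.

A cobordism between cycles $\xi_0$ and $\xi_1$ is a Whitney $(d+1)$-chain in $S\times\mathbb R$ with boundary $\xi_1\times1-\xi_0\times0$. It is supported in $S\times[0,1]$ and is a product near the ends. In particular, the two end cycles are homologous within its support.

**Proof of Theorem 2(1).** Let $S=S_3$, and let $D$ be the flat open disc bounded by the great circle $X$. Since $S$ is a radial graph, it meets the plane of $D$ only in $X$. So $S'=S\cup D$ is Whitney stratified by $X$, $Y$ and $D$. It is a $3$-sphere with a $2$-cell attached, so $H_2(S')\cong\mathbb Z$.

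Let $Z$ support a Whitney $2$-cycle in $S'$. Choose $x_0\in X$ outside the finitely many zero-dimensional strata of $Z$.

Suppose a stratum $W\subset Y$ of $Z$ has $x_0$ in its closure. Then $x_0$ lies in a stratum $A\subset X$ of $Z$ with $0<\dim A<\dim W\le2$. So $A$ is open in $X$ and $\dim W=2$. The frontier of $W$ consists of strata of dimension at most $1$, and $A$ is the only such stratum with $x_0$ in its closure. Thus $W$ is a $(b)$-regular wing, contrary to Theorem 1.

Hence $Z\cap Y\cap U=\emptyset$ for some open $U\ni x_0$. Put $Q=S\setminus(Y\cap U)$, so that $Z\subset Q\cup D$. Since $Q$ coincides with $X$ near $x_0$, local homology at $x_0$ shows that $[X]$ has infinite order in $H_1(Q)$. The boundary map
$$\mathbb Z\cong H_2(Q\cup D,Q)\to H_1(Q)$$
is therefore injective, and $H_2(Q)\to H_2(Q\cup D)$ is onto.

So the class of the cycle in $H_2(S')$ comes from $H_2(Q)$. It is zero, because $Q\subset S$ and $H_2(S)=0$. ∎

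**Proof of Theorem 2(2).** Let $S=S_n$ with $n\ge4$. Suppose the cycles $aX$ and $a'X$ are cobordant, where $a,a'\in\mathbb Z$. We show that $a=a'$.

Let $Z\subset S\times[0,1]$ support the cobordism. Put $Z_X=Z\cap(X\times[0,1])$ and $Z_Y=Z\setminus Z_X$. By Sard's theorem, choose $x_0\in X$ that is a regular value of the projection $A\to X$ for every stratum $A\subset Z_X$ of dimension at most $2$.

We claim that $\overline{Z_Y}$ misses $\{x_0\}\times[0,1]$. Otherwise some point $q=(x_0,t_0)$ lies in a stratum $A\subset Z_X$ and in the closure of a stratum $W\subset Z_Y$. Then $\dim A<\dim W\le3$. By the choice of $x_0$, we have $\dim A=2$ and $\dim W=3$, and near $q$ the stratum $A$ is a graph $t=t(x)$ over $X$. As in the previous proof, the frontier of $W$ near $q$ is contained in $A$.

Apply Lemma 7 with $b=0$, taking $(y,z,t-t(x))$ as the coordinates normal to $A$. Forget the last coordinate in the resulting maps $s(\cdot,\rho)$, and let $\rho\to0$. This gives $2$-Lipschitz sections $V\to Y$ of $\pi$ that converge to the inclusion of $V$. Proposition 6 forbids this, which proves the claim.

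By compactness, there is an open disc $V\ni x_0$ in $X$ such that $\overline{Z_Y}$ misses $V\times[0,1]$. Define
$$F:Z\to X/(X\setminus V)\cong\mathbb S^2$$
by $F(x,t)=[x]$ on $Z_X$, and let $F$ send $\overline{Z_Y}$ to the base point. The two definitions agree on the intersection of these closed sets, so $F$ is continuous.

The map $F$ sends the end cycles to $a$ and $a'$ times a generator of $H_2(\mathbb S^2)$. These cycles are homologous in $Z$, so $a=a'$. ∎

## 8. Whitney's condition $(b)$ does not imply $(b^*)$

**Proof of Theorem 3.** We use the notation of that theorem. On $\{R>0\}$ put
$$v=q/R,\qquad\psi(v)=\frac{v}{1+v^2},\qquad G=z-R^{2/3}\psi(v).$$
Taking real cube roots in the equation of $V$ shows that $Y=\{G=0\}$. The set $Y$ contains every point with $z=q=0$ and $(x,y)\ne0$, so $X\subset\overline Y$. Also $(x,y)\ne0$ everywhere on $Y$.

At points of $Y$, differentiation gives
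$$(G_s,G_t)=R^{-1/3}\psi'(v)\,(-y,x), \tag{5}$$
$$xG_x+yG_y+zG_z=R^{2/3}\bigl(v\psi'(v)-\tfrac13\psi(v)\bigr), \tag{6}$$
$$G_z=1-2zR^{-1/3}\bigl(\tfrac23\psi(v)-v\psi'(v)\bigr). \tag{7}$$
If (5) vanishes then $v=\pm1$, and then (6) does not vanish. Hence $Y$ is a smooth hypersurface.

*Whitney regularity.* The functions $\psi$, $\psi'$ and $v\psi'$ are bounded on $\mathbb R$. By (7), $|\nabla G|\ge1/2$ on $Y$ near $X$. By (5) and (6), the unit normal of $Y$ has components $O(R^{1/6})$ along $X$ and along the unit vector $(0,0,x,y,z)/\sqrt R$. Every secant from a point of $X$ to the given point of $Y$ lies in the span of these mutually orthogonal directions. So $(b)$ holds at every point of $X$.

*Hyperplane sections.* Fix $(\alpha,\beta)\ne(0,0)$ and put $\kappa=(\alpha^2+\beta^2)^{-1/2}$. For $\lambda>0$, define a point $p_\lambda$ by
$$(s,t)=\lambda^2(\beta,-\alpha),\qquad(x,y)=\kappa\lambda^3(\beta,-\alpha),\qquad z=0 .$$
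At this point $q=0$ and $R=\lambda^6$. So $p_\lambda\in Y\cap H$, and $p_\lambda\to0$ as $\lambda\to0$. Moreover, at $p_\lambda$,
$$dG=dz-R^{-1/3}dq=(dz-\alpha\,dx-\beta\,dy)+\kappa\lambda\,(\alpha\,ds+\beta\,dt).$$
Thus $Y$ is transverse to $H$ at $p_\lambda$, and
$$T_{p_\lambda}(Y\cap H)=H\cap\{\alpha s+\beta t=0\}.$$
This space does not depend on $\lambda$ and does not contain $X$. So $(a)$ fails at $0$.

These hyperplanes form an open dense subset of the hyperplanes containing $X$. Hence $(b^*)$ fails. ∎

By [NT], the dimension of $X$ in Theorem 3 is the smallest possible.

## References

[AK] L. Ambrosio, B. Kirchheim, *Rectifiable sets in metric and Banach spaces*, Math. Ann. 318 (2000).

[Cz] M. Czapla, *Definable triangulations with regularity conditions*, Geom. Topol. 16 (2012); arXiv:0904.1308.

[dP] A. du Plessis, *Continuous controlled vector fields*, in Singularity Theory (Liverpool, 1996), London Math. Soc. Lecture Note Ser. 263 (1999).

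[G1] M. Goresky, *Triangulation of stratified objects*, Proc. Amer. Math. Soc. 72 (1978), 193–200.

[G2] M. Goresky, *Whitney stratified chains and cochains*, Trans. Amer. Math. Soc. 267 (1981), 175–196.

[H] M. Hirsch, *Differential Topology*, Springer, 1976.

[Ma] J. Mather, *Notes on topological stability*, Bull. Amer. Math. Soc. 49 (2012).

[MPT] C. Murolo, A. du Plessis, D. Trotman, *On the smooth Whitney fibering conjecture*, J. London Math. Soc. 110 (2024).

[MT] C. Murolo, D. Trotman, *Semidifférentiabilité et version lisse de la conjecture de fibration de Whitney*, Adv. Stud. Pure Math. 43 (2006).

[Mu1] C. Murolo, *A survey on stratified transversality*, in Singularity Theory, World Scientific, 2007.

[Mu2] C. Murolo, *Stratified submersions and condition (D)*, J. Singul. 13 (2015), 179–204.

[Na] J. Nash, *$C^1$ isometric imbeddings*, Ann. of Math. 60 (1954).

[NT] V. Navarro Aznar, D. Trotman, *Whitney regularity and generic wings*, Ann. Inst. Fourier 31 (1981).

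[OT] P. Orro, D. Trotman, *Cône normal et régularités de Kuo–Verdier*, Bull. Soc. Math. France 130 (2002).

[Pa] W. Pawłucki, *Quasi-regular boundary and Stokes' formula for a sub-analytic leaf*, Lecture Notes in Math. 1165 (1985).

[PP] A. Parusiński, L. Păunescu, *Arc-wise analytic stratification, Whitney fibering conjecture and Zariski equisingularity*, Adv. Math. 309 (2017); arXiv:1503.00130.

[Sh] M. Shiota, *Whitney triangulations of semialgebraic sets*, Ann. Polon. Math. 87 (2005).

[Te] B. Teissier, *Variétés polaires II*, Lecture Notes in Math. 961 (1982).

[Tr] D. Trotman, *Stratification theory*, in Handbook of Geometry and Topology of Singularities I, Springer, 2020.

[TV] D. Trotman, G. Valette, *On the local geometry of definably stratified sets*, Contemp. Math. 697 (2017).

[Wh] H. Whitney, *Analytic extensions of differentiable functions defined in closed sets*, Trans. Amer. Math. Soc. 36 (1934).
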